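\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{sub}{Lemma}[lemma]
\newtheorem{defin}{Definition}
\newtheorem{question}{Question}
\newtheorem*{Han}{Hanner's Theorem}
\newcommand{\sm}{\smallsetminus}
\newcommand{\Sph}{\mathbb S}
\newcommand{\XX}{\mathbb X}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\colim}{\operatorname*{colim}}

\begin{document}

\title[Homogeneous absolute retracts]{Homogeneous continua of finite dimension can be absolute retracts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a homogeneous compact absolute retract in every dimension $n\ge 40$. This answers questions of Bing and Borsuk and of West, and disproves the modified Bing--Borsuk conjecture.
\end{abstract}

\maketitle

\section{Introduction}

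The aim of this paper is to show that a homogeneous ANR of finite dimension need not have the homology of a closed manifold, either locally or globally.

\begin{theorem}\label{main}
Let $n\ge 40$ and let $M$ be a compact connected PL $n$-manifold, possibly with boundary. Then there is a homogeneous compact ANR of dimension $n$ which is homotopy equivalent to $M$. In particular, there is a homogeneous compact absolute retract of dimension $n$.
\end{theorem}

A space $X$ is homogeneous if its homeomorphism group acts transitively on it. An ANR (absolute neighborhood retract) of dimension $n$ is a generalized manifold if the groups $H_*(X,X\sm x;\mathbb Z)$ are those of $\mathbb R^n$ at every point. A compact ANR is an absolute retract exactly when it is contractible.

Bing and Borsuk (\cite{BB}) proved that homogeneous compact ANRs of dimension at most 2 are manifolds, and conjectured this in all dimensions. They also asked whether a homogeneous compact absolute retract of finite dimension must be a point, and whether an $n$-dimensional homogeneous compact ANR must have nonzero cohomology in degree $n$. West (\cite{W}) asked whether the Hilbert cube is the only homogeneous compact absolute retract other than a point. These are Questions 3.7, 3.4(1) and 3.9 in the survey \cite{V}. Theorem \ref{main} answers all three in the negative.

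Bryant and Ferry (\cite{BF}) have announced counterexamples to the Bing--Borsuk conjecture in dimensions $n\ge6$. Their spaces are generalized manifolds, so they leave open Bryant's modified conjecture (\cite{Br2}, see also \cite{HR}) that every homogeneous locally compact ANR of finite dimension is a generalized manifold. This is known if the local homology is finitely generated (\cite{Bre}, \cite{Br1}), and under homological arc-homogeneity (\cite{Br3}). A compact generalized $n$-manifold has $H_n(X;\mathbb Z/2)\neq0$. So Theorem \ref{main} gives a counterexample whenever $\partial M\ne\emptyset$.

Our starting point is the proof by Kallipoliti and Papasoglu (\cite{KP}) that no arc separates a simply connected homogeneous Peano continuum. They use Effros' theorem (\cite{E}) to push the end of one separating arc across another, and then reach a contradiction from Alexander's lemma. The principle is that a local cycle in a homogeneous space cannot have a free edge. In a homogeneous ANR, pushing by small homeomorphisms shows in the same way that a class in $H_n(X,X\sm U)$ which is nonzero at $x\in U$ is nonzero near $x$; compare \cite{BB}, \cite{Bre}. In other words the local homology sheaf is Hausdorff. We run this argument backwards. We impose the Hausdorff condition on finite approximations of a space, and show that it suffices to push any point across any edge (Lemmas \ref{move} and \ref{push}).

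The space is a projective Fra\"\i ss\'e limit. This method is due to Irwin and Solecki (\cite{IS}), and it was applied to the Menger curve in \cite{PS}. Obtaining an ANR as a limit of controlled homotopy equivalences follows \cite{BFMW}. The main work is to amalgamate the approximations without raising the dimension.

The bound 40 comes from stable range estimates, and we have not tried to lower it.

\begin{question}
What is the least dimension of a homogeneous compact absolute retract which is not a point?
\end{question}

\section{Preliminaries}

Posets are finite and maps between them preserve order. Homotopical properties of a poset $B$ refer to its nerve $|B|$, and connected posets are nonempty. A subset is open if it is closed upwards. We put $O_b=\{y:y\ge b\}$ and $\bar b=\{y:y\le b\}$.

We work in the stable $\infty$-category of finite spectra (\cite{L}), with sphere spectrum $\Sph$. All limits and colimits are homotopy limits and colimits. We write $G/F$ for the cofiber of a map $F\to G$, and call $G$ an extension of $F$ and $G/F$.

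\begin{defin}
A sheaf $F$ on $B$ is a functor $b\mapsto F_b$ from $B$ to finite spectra. For $A\subset B$ we put $\Gamma(A;F)=\lim_AF$, and $\Gamma F=\Gamma(B;F)$. If $Z$ is closed and $s$ is the inclusion of its complement, $\Gamma_ZF$ is the fiber of $F\to s_*s^*F$; we also regard it as a sheaf on $Z$.

Let $I_b$ be the sheaf equal to $\Sph$ on $\bar b$ and to $0$ elsewhere. A $d$-cell at $b$ is the sheaf $\Sigma^dI_b$. We write $F\le d$ (respectively $F\ge d$) if $F$ is an iterated extension of cells of dimension at most (respectively at least) $d$. The value of $F$ at $b$ is $F(b)=\operatorname{Hom}(I_b,F)$.
\end{defin}

Filtering by the sheaves $\Gamma_ZF$ shows that $F$ is an iterated extension of sheaves $I_b\otimes F^b$, where
$$F^b=\operatorname{fib}\big(F_b\to\Gamma(O_b\sm b;F)\big)=F(b)\big/\colim_{y<b}F(y).$$
The spectrum $I_b(y)$ is $\Sph$ for $y\ge b$ and $0$ otherwise. So a sheaf can equally well be described by the functor $b\mapsto F(b)$; compare \cite{Cu}. A map $f$ of posets gives adjoint functors $f^*\dashv f_*\dashv f^!$, with
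$$f_*I_y=I_{fy},\qquad (f_*F)(b)=\colim_{fy\le b}F(y),\qquad (f^!G)(y)=G(fy).$$
Let $D_B$ be the sheaf with constant values $\Sph$. A map $F\to D_B$ is the same as a map $\Gamma F\to\Sph$.

The following facts come from the filtration above and are used without comment. They describe a weight structure in the sense of \cite{Bo}.
\begin{itemize}
\item $F\le d$ if and only if $H_i(F_b;\mathbb Z/p)=0$ for all $b$, all $i>d$ and all primes $p$. Also $F\ge d$ if and only if $\pi_iF(b)=0$ for all $b$ and all $i<d$.
\item If $F\le d$ and $G\ge d+1$, every map $F\to G$ is null. Every $F$ has a skeleton $F^{\le d}\le d$ with $F/F^{\le d}\ge d+1$. If $d\le F\le d$, then $F$ is a sum of $d$-cells.
\item The functors $f_*$ and $\Gamma_Z$, and restriction to open sets, preserve both kinds of bound. The functor $f^*$ preserves upper bounds and $f^!$ preserves lower bounds.
\end{itemize}

\begin{defin}
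A map $f:T\to B$ is smooth if $\{y'\ge y: fy'=b\}$ is contractible whenever $fy\le b$. It is proper if $f^{op}$ is smooth.
\end{defin}

These notions are Grothendieck's (see \cite{Ci}, \S4.4). By Quillen's Theorem A, smooth maps are closed under composition, base change and restriction to open sets, and $(f_*F)(b)$ is the colimit of the values of $F$ on the fiber $f^{-1}(b)$. Hence, if $f$ is smooth and $f',g'$ are the base changes of $f$ and of any map $g$ to $B$, then
\begin{equation}\label{bc}
g^!f_*=f'_*g'^!,\qquad f^*g_*=g'_*f'^*.
\end{equation}
In particular $f^*I_b$ is the direct image of the constant sheaf $\Sph$ on $f^{-1}(b)$. So if the reduced homology of the fibers vanishes below degree $k$, then
\begin{equation}\label{est}
\begin{aligned}
F\le d\ &\Longrightarrow\ f_*f^*F/F\le d-k,\\
F\ge d\ &\Longrightarrow\ \operatorname{fib}(f_*f^!F\to F)\ge d+k.
\end{aligned}
\end{equation}
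For contractible fibers we get $f_*f^*=\mathrm{id}=f_*f^!$.

Taking Spanier--Whitehead duals of the values turns sheaves on $B$ into sheaves on $B^{op}$. This duality commutes with $f_*$, and exchanges $f^*$ with $f^!$ and $\le d$ with $\ge-d$. So proper maps have the dual properties. For example, $(f_*F)_b=\Gamma(f^{-1}(b);F)$ if $f$ is proper.

\begin{defin}
Let $\check B$ be the set of nonempty chains of $B$, ordered by reverse inclusion. Let $\mu:\check B\to B$ send a chain to its least element. A map $f$ induces a map $\check f$ of chains. If $Z\subset B$ is closed, we write $\Gamma_Z$ also for $\Gamma_{\mu^{-1}Z}$.
\end{defin}

The map $\mu$ is proper with contractible fibers, and $\check f$ is always smooth. The fiber of $\check f$ over $\beta$ is homotopy equivalent to the preimage under $|f|$ of the barycenter of $\beta$. If $f$ is smooth, it is also equivalent to $f^{-1}(\mu\beta)$: forget the parts of a chain over the other elements of $\beta$, one at a time from the top. Each step is smooth with contractible fibers.

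For every cartesian square of posets, with $f',g'$ as above, we have
\begin{equation}\label{cbc}
\check g^*\check f_*=\check f'_*\check g'^*.
\end{equation}
Indeed, for a chain $\beta$ the map $\beta\to g\beta$ is smooth with contractible fibers. So is its base change along $f$, and so is the induced map of chains. This gives \eqref{cbc} at the stalk $\beta$. The same argument for $O_y\to O_{fy}$ shows that
\begin{equation}\label{mu}
\mu_*\check f^*=f^*\mu_*\qquad\text{if $f$ is smooth.}
\end{equation}

\begin{lemma}\label{one}
Let $f:T\to B$ have connected fibers and let $N$ be a sheaf on $T$.

(a) Suppose that $f$ is smooth and $L\to f_*N\to H$ is a cofiber sequence with $L\le d$ and $H\ge d+1$. Then it is the image under $f_*$ of a cofiber sequence $N''\to N\to N'$ with $N''\le d$ and $N'\ge d$.

(b) Suppose that $f$ is proper and $f_*N\ge d$. Then there is a cofiber sequence $N''\to N\to N'$ with $N''\le d$, $N'\ge d$ and $f_*N''=0$.
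\end{lemma}

\begin{proof}
(a) Put $N_1=N/N^{\le d-1}$. The map $f_*N^{\le d-1}\to f_*N$ lifts to $L$. The cofiber $E$ of the lift is $\le d$. It is also $\ge d$, being the fiber of $f_*N_1\to H$. So $E$ is a sum of $d$-cells.

Consider one of them, $\Sigma^dI_b$, and choose a spanning tree in the comparability graph of the fiber $\Phi=f^{-1}(b)$. Let $\tau_y$ be the dual of the unreduced suspension spectrum of the part of the tree in $O_y$. The sheaf $\tau$ on $\Phi$ has a $0$-cell for each vertex and a $(-1)$-cell for each edge. The map from the constant sheaf $\Sph$ to $\tau$ has fiber $\le-1$, and it gives $\Gamma\tau=\Sph$. As $N_1\ge d$, the adjoint map $f^*\Sigma^dI_b\to N_1$ extends over the direct image of $\Sigma^d\tau$.

Summing over the cells, we get $R\to N_1$ with $d-1\le R\le d$ and $f_*R=E$. Take $N'=N_1/R$.

Part (b) is the dual of the case $H=0$ of (a).
\end{proof}

\begin{defin}
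Let $f_c:B_c\to B$, $0\le c\le r$, be smooth with simply connected fibers. An open subset $T$ of their fiber product is a product domain in each of the following cases.
\begin{itemize}
\item $r=1$ and $T$ is the whole fiber product.
\item $r=3$, the nerves of the fibers of $f_1,f_2,f_3$ are trees, and the projections of $T$ to $B_0\times_BB_c$ and to $B_0\times_BB_c\times_BB_{c'}$ have contractible fibers for all distinct $c,c'\ge1$.
\end{itemize}
We denote the projections of $T$ by $\pi_c:T\to B_c$.
\end{defin}

\begin{lemma}\label{several}
Let $N$ be a sheaf on a product domain, and let $L_c\to\pi_{c*}N\to H_c$ be cofiber sequences with $L_c\le d$ and $H_c\ge d+3$. Then they are the images of a single cofiber sequence $N''\to N\to N'$ with $N''\le d+1$ and $N'\ge d-3$.
\end{lemma}

\begin{proof}
Suppose first that $B$ is a point. Lemma \ref{one}(a) for $\pi_0$ gives $N_0''\to N\to N_0'$. For $c\ge1$ lift $\pi_{c*}N_0''$ to $L_c$, and let $E_c$ be the cofiber of the lift. Then $E_c$ is the fiber of $\pi_{c*}N_0'\to H_c$, and $d\le E_c\le d+1$. Since $\Gamma N_0'=\Gamma H_0$ and $\Gamma H_c$ are both $\ge d+3$, we get $\Gamma E_c=0$.

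The reduced cohomology of $B_0$ vanishes below degree 2. Apply Lemma \ref{one}(a), with bound $-2$, to the constant sheaf on $B_0$ and the map to a point. We get $\Sph\to\tau$ with fiber $\le-2$, $-2\le\tau\le0$ and $\Gamma\tau=\Sph$. Let $R_c$ be the pullback to $T$ of $\tau\boxtimes E_c$. The constant sheaf on a tree is $\ge-1$, so $d-4\le R_c\le d+1$. The definition of a product domain gives $\pi_{c*}R_c=E_c$, and $\pi_{c'*}R_c=0$ for $c'\ne c$. The map $\pi_c^*E_c\to R_c$ has fiber $\le d-1$, so $\pi_c^*E_c\to N_0'$ extends over $R_c$. Take $N'=N_0'/\bigoplus R_c$.

In general we use induction on the size of $B$. Let $b$ be minimal. Let $i$ denote the inclusions of the fibers over $b$, and $s$ those of their open complements. Let $i_\sharp$ be extension of values by zero, the right adjoint of $i^!$. It preserves lower bounds, and it commutes with $\pi_{c*}$ because $\pi_c$ is smooth.

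The first case gives $i^!N\to N^1$. Let $F$ be the fiber of $N\to i_\sharp N^1$, and let $H'_c$ be the fiber of $H_c\to i_\sharp i^!H_c$. Then $H'_c\ge d+3$ and $H'_c=s_*s^*H_c'$, and there are cofiber sequences $L_c\to\pi_{c*}F\to H_c'$. Induction gives $s^*F\to N^2$. Let $N''$ be the fiber of $F\to s_*N^2$. Then $\pi_{c*}N''=L_c$. Both $i^!N''$ and $s^*N''$ are $\le d+1$, and $N/N''$ is an extension of $s_*N^2$ and $i_\sharp N^1$.
\end{proof}

\begin{lemma}\label{split}
Let $Z$ be closed and let $F\to G$ satisfy $G/F\le d$ and $\Gamma_ZF\ge d$. Then there is a map $G\to G'$, an equivalence off $Z$, such that $\Gamma_ZF=\Gamma_ZG'$ and $G'/F\le d$.
\end{lemma}

\begin{proof}
The map $\Gamma_Z(G/F)\to\Sigma\Gamma_ZF$ is null, so $\Gamma_ZG=\Gamma_ZF\oplus L$. Take $G'=G/L$. Then $G'/F=s_*s^*(G/F)$, where $s$ is the inclusion of the complement of $Z$.
\end{proof}

We will recognize ANRs by the following result of \cite{Ha}.

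\begin{Han}
A compact metric space $X$ is an ANR if, for every $\varepsilon>0$, its identity is $\varepsilon$-homotopic to a map which factors through a compact polyhedron.
\end{Han}

\section{Proof of Theorem \ref{main}}

We fix $n\ge40$. We define a countable category of finite approximations, show that it has amalgamation, and take a generic inverse sequence in it.

\begin{defin}
A sheaf is low if it is $\le n-9$. A sheaf $F$ is Hausdorff if $F\le n$ and the maps $H_n(F_b;\mathbb Z/p)\to H_n(F_{b'};\mathbb Z/p)$ are injective for all $b\le b'$ and all primes $p$.

A sheaf $F$ on $\check B$ is $d$-tame if $F_\beta\to F_{\beta'}$ has fiber $\le d$ whenever $\beta\le\beta'$ and $\mu\beta=\mu\beta'$. It is tame if it is $(n-5)$-tame.
\end{defin}

Being Hausdorff and being $d$-tame are local conditions, preserved by extensions and by the functors $\check f^*$. Sheaves $\le n-1$ are Hausdorff. Sheaves $\le d$ and sheaves $\mu^*G$ are $d$-tame.

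If $F$ is $d$-tame, then
\begin{equation}\label{nu}
F/\mu^*\mu_*F\le d+1.
\end{equation}
Indeed, $(\mu_*F)_b$ is the limit over $\mu^{-1}(b)$, which has greatest element $\{b\}$. So the maps from $(\mu_*F)_b$ and from $F_\beta$, $\beta\in\mu^{-1}(b)$, to $F_{\{b\}}$ all have fibers $\le d$. In particular $\mu_*F$ is Hausdorff if $F$ is tame and Hausdorff.

Given a map $\mu_*F\to C$, we write $F\cup C$ for the pushout of $F$ and $\mu^*C$ under $\mu^*\mu_*F$. It satisfies $\mu_*(F\cup C)=C$.

\begin{defin}
A model is a poset $B$ with a tame Hausdorff sheaf $\Om$ on $\check B$ and a map $\om=\mu_*\Om\to D_B$, called the trace, such that $D_B/\om\ge n-11$. For a weak model we only require $D_B/\om\ge n-18$.
\end{defin}

One should think of $\om$ as the stable homology of a space over $B$. The sheaf $\Om$ also records how classes may continue along the frontiers between strata. We always write $\om_1,\om',\dots$ for $\mu_*\Om_1,\mu_*\Om',\dots$

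\begin{defin}
A refinement between models $(B_1,\Om_1)$ and $(B,\Om)$ is a smooth map $f:B_1\to B$ with simply connected fibers, for which there is a map $\check f^*\Om\to\Om_1$ with the following properties.
\begin{itemize}
\item[(R1)] $K=\Om_1/\check f^*\Om$ is tame and Hausdorff.
\item[(R2)] $\Delta=\check f_*\Om_1/\Om$ is $(n-3)$-tame and $\mu_*\Delta=0$. The resulting equivalence $\om=f_*\om_1$ preserves traces.
\item[(R3)] There is a map $\check f_*\Om_1\to\Om^+$ such that $\Om^+/\Om$ is low.
\end{itemize}
\end{defin}

By \eqref{nu} we have $\Delta\le n-2$. Comparing $\om\to f_*D_{B_1}\to D_B$ shows that the reduced homology of the fibers of $f$ vanishes below degree $n-12$. Conditions (R1), (R3) and the tameness of $\Delta$ survive if $\Om_1$ is followed by a map with low cofiber.

\begin{defin}
A handle between models $(B',\Om')$ and $(B,\Om)$ is a map $u:B'\to B$ with the following properties.
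\begin{itemize}
\item[(H1)] $B$ is an open subset of $B'$, with inclusion $s$, and $u$ is a retraction. The complement is $Z=Z_0\times\Lambda$, where $\Lambda$ has a least element $0$; we identify $Z_0$ with $Z_0\times0$. The map $u|_Z$ factors through the projection $\rho:Z\to Z_0$, and $z\le uz$ for $z\in Z_0$.
\item[(H2)] There is a map from $\check u^*\Om$ to a tame Hausdorff sheaf $\Om^\circ$, which is an equivalence over $\check B$. The sheaf $R=\Gamma_Z\Om^\circ$ on $\mu^{-1}Z$ satisfies $R\ge n-9$ and $\rho_*\mu_*R=0$. It is good, meaning that it is an iterated extension of sheaves $\ge n-7$ and sheaves of the form $\mu^!F$.
\item[(H3)] There are a sheaf $A\le n-11$ on $Z_0$ and a map $A\to u^!\om$ on $Z_0$ with cofiber $\ge n-11$. There is a map $\Om^\circ\to\Om'$ with low cofiber, which identifies $\om'$ with the pushout of
$$\om^\circ\longleftarrow s_*u_*A\longrightarrow i_*A.$$
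Here $i$ is the inclusion of $Z_0$. The left map is the unique lift of $s_*u_*A\to s_*\om$, and the right map comes from $z\le uz$.
\end{itemize}
These conditions give $u_*\om'=u_*\om^\circ=\om$, and we require that this preserves traces.
\end{defin}

Note that $\rho_*$ is restriction to $Z_0$. For $b\in B$ the map $\om'(b)\to\om(b)$ has fiber $\ge n-9$, and for $t\in Z$ we have $\om'(t)=\mu_*R(t)\oplus A(\rho t)$. So any data as in (H1)--(H3) make $(B',\Om')$ a model. Also $B'$ deforms onto $B$ over $B$, first by $\rho$ and then by $u$.

A \emph{morphism} is a composition of refinements and handles, regarded as a map of posets. A morphism $f$ gives $\om=f_*\om_1$, compatibly with traces. For every subset $E$ of its target, $f^{-1}E\to E$ is surjective and induces isomorphisms on $\pi_0$ and $\pi_1$.

\medskip

We first return from sheaves to spaces. Let $Y$ be a finite simplicial complex with face poset $P(Y)$, and let $\lambda:P(Y)\to B$ be a map. For closed $E\subset B$ let $Y(E)$ be the union of the simplices with labels in $E$, and put $Y(b)=Y(\bar b)$. The sheaf $\om_Y=\lambda_*D_{P(Y)}$ has values $\Sigma^\infty Y(b)_+$. It does not change when $Y$ is subdivided.

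\begin{lemma}\label{real}
Every weak model has a realization: a complex $Y$ as above with $\dim Y\le n$, with all $Y(b)$ $(n-20)$-connected, and with $\om_Y=\om$ over $D_B$.
\end{lemma}

\begin{proof}
Put $k=n-19$. Start with the $k$-skeleton $Y$ of $|B|$, labelling each chain by its greatest element. Each $Y(b)$ is $(k-1)$-connected. The map $\om_Y\to D_B$ lifts to $\om$, and $k\le\om/\om_Y\le n$.

Take a cell $\Sigma^dI_b\to\om/\om_Y$ of least dimension. After splitting off $\Sph$ from $\om_Y(b)$ and $\om(b)$ by a base point, its boundary is a class in the stable group $\pi^s_{d-1}Y(b)$. Since $d-1\le n-1\le2k-1$, Freudenthal's theorem represents this class by a simplicial map from a sphere. Attach its mapping cone, giving the new simplices the label $b$. The map to $\om$ extends over $D_B$, and the cofiber has one cell fewer. As $d\ge k$, connectivity is preserved. We finish by induction.
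\end{proof}

\begin{lemma}\label{fine}
Let $Y$ be a realization of a weak model $(B,\Om)$. Put
$$B_Y=\{(\sigma,b)\in P(Y)\times B:\lambda\sigma\le b\},$$
with projection $g$ to $B$. There are a model $(B_Y,\Om')$ and a map $\check g^*\Om\to\Om'$ such that this map and its adjoint have low cofibers. Moreover $g_*$ takes the trace $\om'\to D_{B_Y}$ to an equivalence between copies of $\om$. In particular $g$ is a refinement if $(B,\Om)$ is a model.
\end{lemma}

\begin{proof}
The map $g$ is smooth with fibers $P(Y(b))$, so $g_*D_{B_Y}=\om$. Let $N$ be the cofiber of the adjoint map $g^*\om\to D_{B_Y}$. By \eqref{est} we have $g_*N\le20$. Apply Lemma \ref{one}(a) with $d=n-11$ and $H=0$. Let $\om'$ be the fiber of $D_{B_Y}\to N'$, and put $\Om'=\check g^*\Om\cup\om'$, using \eqref{mu}. Then $\Om'/\check g^*\Om=\mu^*N''$ is low. By \eqref{est}, so is $\check g_*\Om'/\Om$.
\end{proof}

The next three lemmas give amalgamation.

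\begin{lemma}\label{RR}
Let $f_c:(B_c,\Om_c)\to(B,\Om)$ be refinements and let $T$ be a product domain for them. Then there are a model $T'$ and a map $g:T'\to T$ such that all the maps $\pi_cg$ are refinements.
\end{lemma}

\begin{proof}
Let $P$ be the pushout of the sheaves $\check\pi_c^*\Om_c$ under the pullback of $\Om$. Then $P/\check\pi_c^*\Om_c=\bigoplus_{a\ne c}\check\pi_a^*K_a$. This quotient and $P$ are therefore tame and Hausdorff.

Let $G_c$ be the pushout of $\Om_c$ and the sheaves $\check f_c^*\check f_{a*}\Om_a$, $a\ne c$, under $\check f_c^*\Om$. The projections of $T$ to $B_c$ and to $B_c\times_BB_a$ are smooth. Their fibers are simply connected, with no reduced homology below degree $n-12$. By \eqref{est} and \eqref{cbc}, the natural map $G_c\to\check\pi_{c*}P$ has cofiber $\le13$. It is an equivalence if $r=3$ and $c=0$. Also $G_c/\Om_c=\bigoplus\check f_c^*\Delta_a$.

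Hence $\check\pi_{c*}P/\Om_c$ is $(n-3)$-tame. Pushing out along the maps to the $\check f_c^*\Om_a^+$ shows that $P$ satisfies (R3). Put $Q=\mu_*P$. By \eqref{mu} we have $E_c=\pi_{c*}Q/\om_c\le13$.

We claim that the trace extends from $\Gamma\om$ to $\Gamma Q$. It suffices to show that $\Gamma Q/\Gamma\om\le0$. If $r=3$ then $E_0=0$. If $r=1$, put $F=\om_1/f_1^*\om$. By \eqref{bc} we have $E_1=\pi_{1*}\pi_1^*F/F$. Filtering over $B$, we see that $\Gamma E_1$ is an extension of the spectra $(f_{1*}F)^b$, each smashed with the dual of the reduced suspension spectrum of $f_0^{-1}(b)$. Since $f_{1*}F\le13$, we get $\Gamma E_1\le13-(n-12)\le0$. The claim follows.

Now put $N=D_T/Q$ and $H_c=\pi_{c*}D_T/\om_c$. By \eqref{est} we have $H_c\ge n-12$. So $E_c\to H_c$ is null and $\pi_{c*}N=\Sigma E_c\oplus H_c$. Apply Lemma \ref{several} with $d=n-15$, and let $C$ be the fiber of $D_T\to N'$. Then $\pi_{c*}C=\om_c$, the sheaf $C/Q$ is low, and $D_T/C\ge n-18$. So $(T,P\cup C)$ is a weak model, and we apply Lemmas \ref{real} and \ref{fine} to it. All the cofibers introduced after $P$ are low, so (R1)--(R3) hold.
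\end{proof}

\begin{lemma}\label{HR}
Let $u:(B',\Om')\to(B,\Om)$ be a handle and let $f:(B_1,\Om_1)\to(B,\Om)$ be a refinement. Then $T=B'\times_BB_1$ carries a model for which $u_1:T\to B_1$ is a handle and $\pi:T\to B'$ is a refinement.
\end{lemma}

\begin{proof}
The map $\pi$ is smooth, with the fibers of $f$. The map $u_1$ satisfies (H1), with $Z_1=\pi^{-1}Z=\pi^{-1}Z_0\times\Lambda$.

Let $P$ be the pushout of $\check\pi^*\Om^\circ$ and $\check u_1^*\Om_1$ under the pullback of $\Om$. It restricts to $\Om_1$ over $\check B_1$. It is tame and Hausdorff, because $P/\check\pi^*\Om^\circ=\check u_1^*K$. By \eqref{est} and \eqref{cbc}, the map
$$\Om^\circ\sqcup_{\check u^*\Om}\check u^*\check f_*\Om_1\longrightarrow\check\pi_*P$$
has cofiber $\le13$. Hence $\Delta_0=\check\pi_*P/\Om^\circ$ is $(n-3)$-tame and $\le n-2$. Push out along the map to $\check u^*\Om^+$ and apply Lemma \ref{split}. We get a map
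\begin{equation}\label{plus}
\check\pi_*P\longrightarrow\Om^{\circ+}
\end{equation}
such that $\Om^{\circ+}/\Om^\circ$ is low and $\Gamma_Z\Om^{\circ+}=R$.

We now modify $R_0=\Gamma_{Z_1}P$. For this we work on $Z$, $Z_1$ and their preimages under $\mu$. The map \eqref{plus} gives a retraction $\check\pi_*R_0\to R$, and hence a map $R_0\to\check\pi^!R$. It splits $\pi_*\mu_*R_0$ as $\mu_*R\oplus E$, where $E=\mu_*\Gamma_Z\Delta_0\le n-2$.

We have $\rho_*\mu_*R_0=0$, and so $\rho_*E=0$. To see this, check the three terms of the pushout $P$. For $\check\pi^*\Om^\circ$ use \eqref{bc} and \eqref{mu}. The other two are pulled back by $\check u_1$. For $z\in\pi^{-1}Z_0$ the poset $O_z$ deforms onto $O_z\cap B_1=O_{u_1z}$ over $B_1$. So $\check O_z\to\check O_{u_1z}$ has contractible fibers, and such a pullback has the same sections over $\check O_z$ and over $\check O_{u_1z}$.

Put $G=\rho_*\mu_*\check\pi^!R$. The natural map $\mu_*\check\pi^!R\to\pi^!\mu_*R$ has fiber $\ge n-8$. This is clear for sheaves $\ge n-7$, the fiber is zero for sheaves $\mu^!F$, and $R$ is good. Since $\rho$ is smooth, $\rho_*\pi^!\mu_*R=\pi^!\rho_*\mu_*R=0$. Therefore $G\ge n-8$. Let
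$$V=\operatorname{fib}\big(\check\pi^!R\to\mu^!\rho^!G\big).$$
Then $V$ is good, $V\ge n-9$ and $\rho_*\mu_*V=0$. The map from $R_0$ lifts to $V$, because $\rho_*\mu_*R_0=0$. By \eqref{est}, the fiber of $\check\pi_*\check\pi^!R\to R$ is $\ge2n-21$, and hence so is $\pi_*G$. It follows that
$$\pi_*\mu_*V=\mu_*R\oplus H,\qquad H\ge2n-22.$$

In particular $E\to\pi_*\mu_*V$ is null. So the map to $V$ extends over $R_1=R_0/\mu^*\pi^*E$. By \eqref{est} we have $\pi_*\mu_*(V/R_1)=L\oplus H$ with $L\le12$.

The sheaf $\mu_*(V/R_1)$ vanishes on $\pi^{-1}Z_0$. Extension by zero from the complement of this set sends $I_t$ to the fiber of $I_t\to I_{\rho t}$. So it commutes with $\pi_*$, preserves upper bounds, and decreases lower bounds by at most one. Apply Lemma \ref{one}(a) on the complement with $d=n-5$. We obtain $N_1\to\mu_*(V/R_1)$ with $N_1\le n-5$, $\rho_*N_1=0$, $\pi_*N_1=L$ and cofiber $\ge n-6$.

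Next apply Lemma \ref{one}(b) to $\mu$ and $(V/R_1)/\mu^*N_1$, with $d=n-6$. This gives a further quotient $N'\ge n-6$ of $V$. Let $R_2$ be the fiber of $V\to N'$. Then $R_2$ is good, $R_2\ge n-9$, $\rho_*\mu_*R_2=0$ and $\pi_*\mu_*R_2=\mu_*R$. The quotient $R_2/R_0$ is an extension of $\Sigma\mu^*\pi^*E\le n-1$ and a sheaf $\le n-5$. So it is tame and Hausdorff, and by \eqref{est} its image under $\check\pi_*$ is $(n-3)$-tame.

Put $\Om_T^\circ=P\sqcup_{R_0}R_2$. This satisfies (H2), and $\pi_*\om_T^\circ=\om^\circ$. The map \eqref{plus} extends over $\check\pi_*\Om_T^\circ$, since $R_0\to\check\pi^!R$ factors through $R_2$. So $\check\pi^*\Om^\circ\to\Om_T^\circ$ satisfies (R1)--(R3), apart from the condition on traces.

It remains to lift $A$. We work on $Z_0$ and $\pi^{-1}Z_0$, where $\pi_*u_1^!\om_1=u^!\om$ by \eqref{bc}. Let $W$ be the fiber of $u_1^!\om_1\to\pi^!(u^!\om/A)$. By \eqref{est}, the map $\pi_*W\to A$ has cofiber $\ge2n-23$. So it has a section, with cofiber $\ge2n-24$. Lemma \ref{one}(a) with $d=n-11$ gives $A_1\to W$ with $A_1\le n-11$, $\pi_*A_1=A$ and $u_1^!\om_1/A_1\ge n-11$.

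Define $\om_T$ from $\om_T^\circ$ and $A_1$ as in (H3). Then $\pi_*\om_T=\om'$, by uniqueness of the lift in (H3). Put
$$\Om_T=\big(\Om_T^\circ\sqcup_{\check\pi^*\Om^\circ}\check\pi^*\Om'\big)\cup\om_T.$$
Both $\om'/\om^\circ$ and $\om_T/\om_T^\circ$ are $\le n-10$, so the operation $\cup\,\om_T$ has low cofiber. Hence (H3) holds, with the trace induced from $\om$. Pushing out along $\Om^\circ\to\Om'$ preserves (R1)--(R3), and by \eqref{est} all further cofibers are low. So $\pi$ is a refinement.
\end{proof}

\begin{lemma}\label{HH}
Let $u':B'\to B$ and $u'':B''\to B$ be handles. Then $T=B'\cup_BB''$ carries a model for which the retractions $r':T\to B'$ and $r'':T\to B''$, given by $u''$ and $u'$, are handles.
\end{lemma}

\begin{proof}
Condition (H1) is clear. The open sets $\check B'$ and $\check B''$ cover $\check T$. So $\Om'^\circ$ and $\Om''^\circ$ glue along $\Om$ to a tame Hausdorff sheaf $F$, which receives maps from $\check r'^*\Om'^\circ$ and $\check r''^*\Om''^\circ$.

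Push $F$ out along $\check r'^*\Om'^\circ\to\check r'^*\Om'$, and apply Lemma \ref{split} to the closed set $\mu^{-1}Z''$. We get $F\to F'$ with low cofiber, where $F'$ restricts to $\Om'$ and $\Gamma_{Z''}F'=R''$. So $F'$ satisfies (H2) for $r'$. Define $F''$ symmetrically, and put $\Om_T=F'\sqcup_FF''$.

The sheaf $\om''/\om''^\circ$ is $\le n-10$ and $R'\ge n-9$. So the extension $\mu_*F\to\mu_*F''$ is determined by its restriction to $B''$. It is therefore the pushout defined by $A''$ as in (H3). Hence $\om_T$ is obtained from $\mu_*F'$ by this pushout.

The required map $A''\to r'^!\om'$ comes from lifting $u''_*A''\to\om$ to $\om'^\circ$. Its cofiber is $\ge n-11$, because $\om'(b)\to\om(b)$ has fiber $\ge n-9$ for $b\in B$. This proves (H3) for $r'$, and the argument for $r''$ is the same.
\end{proof}

By Lemmas \ref{RR}, \ref{HR} and \ref{HH}, applied one square at a time, \emph{any two morphisms with the same target can be completed to a commutative square of morphisms.}

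\medskip

We come to the construction which moves points. Let $(B,\Om)$ be a model, let $b\in B$, and let $w$ be a maximal element of $O=O_b$. Let $J$ be the poset $\{1,2,3\}$ in which $2$ lies below the incomparable elements $1$ and $3$. Let $U$ be the disjoint union of $B$ and $O\times J$. We enlarge $U$ in four ways, each time taking the order generated by the stated relations.
\begin{itemize}
\item $S_0=U\cup\{e\}$, with $e<b$ and $e<(b,1)$.
\item $S_1=U\cup(O\times0)$, with $(y,0)<y$ and $(y,0)<(y,1)$. Put $e_1=(b,0)$.
\item $S_2=U\cup\{e_2,h\}$, with $e_2<b$, $e_2<h$, $h<w$ and $h<(b,1)$.
\item $S_3=(S_1\cup_US_2)\cup\{e_3\}$, with $e_3<e_1$ and $e_3<e_2$.
\end{itemize}
For $k=1,2$, let $\iota_k:S_0\to S_k$ be the inclusion with $e\mapsto e_k$. Let $r_k:S_k\to S_0$ collapse the complement of $U$ to $e$. Let $u_k:S_3\to S_k$ collapse the complement of $S_k$ to $e_k$. Finally define retractions $v_k:S_k\to B$ by
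$$v_1(y,j)=y,\qquad v_2(e_2)=b,\qquad v_2(h)=v_2(y,j)=w.$$
Both $v_1$ and $v_2$ are smooth with contractible fibers. The fibers of $v_1$ are points or paths.

\begin{lemma}\label{move}
There are models on $S_1,S_2,S_3$ for which $v_1,v_2$ are refinements and $u_1,u_2$ are handles.
\end{lemma}

\begin{proof}
On $O$, form the pushout of $\om$ and the constant sheaf $\om_w$ under the constant sheaf $\om_b$. Let $\Theta\ge n-1$ be its quotient by an $(n-2)$-skeleton.

Here the Hausdorff condition is essential. It shows that $\om/\om_b\le n$ on $O$. The group $H_n(\om_y/\om_b)$, with coefficients $\mathbb Z/p$, is an extension of $H_n(\om_y)/H_n(\om_b)$ and a subgroup of $H_{n-1}(\om_b)$. So $\om/\om_b$ is Hausdorff, and so is the constant sheaf $\om_w/\om_b$. It follows that $\Theta/\om_w$ and $\Theta/\om$ are Hausdorff.

For $k=1,2$, let $\theta_k$ be obtained from $v_k^*\om$ by replacing it, over the open set $O\times J$, by the pullback of $\Theta$. These two sheaves have a common restriction $\theta_0$ to $S_0$, and there are maps $r_k^*\theta_0\to\theta_k$. Let $\theta_3$ be the pushout of $u_1^*\theta_1$ and $u_2^*\theta_2$ under the pullback of $\theta_0$. It restricts to $\theta_k$ on $S_k$ and has stalk $\om_b$ at $e_3$. These sheaves have two properties.
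\begin{itemize}
\item[(i)] For $k=1,2$ the sheaf $\theta_k/v_k^*\om$ is Hausdorff, and it has zero sections over $v_k^{-1}E$ for every $E\subset B$. Indeed, it is extended by zero from $O\times J$, is constant in the direction of $J$, and $O\times J$ is attached only along $O\times1$.
\item[(ii)] For $0\le k\le3$ we have $\Gamma_{S_k\sm B}\theta_k\ge n-3$. Over $O\times J$ this is clear. The sheaf $\Gamma_{S_k\sm U}\theta_k$ is the pullback of $\Sigma^{-1}\Theta$ along the map sending $(y,0)$ to $y$ and the other points to $b$. Its lowest possible cells are those of $\Sigma^{-2}\Theta_b$, at $e_3$.
\end{itemize}

We must extend these sheaves to chains. A \emph{lift} of a sheaf $\theta$ is a sheaf $G$ under $\mu^*\theta$ such that $G/\mu^*\theta$ is tame and $\le n-4$. It is \emph{exact} if $\mu_*G=\theta$. By \eqref{nu}, $\Om$ is an exact lift of $\om$. Coproducts of lifts are taken under $\mu^*\theta$. Given $g^*\theta\to\theta'$ and a lift $G$ of $\theta$, the pushout $g^\sharp G$ of $\check g^*G$ and $\mu^*\theta'$ under $\mu^*g^*\theta$ is a lift of $\theta'$.

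\begin{sub}\label{hull}
Let $Z$ be closed with complement $W$, and let $\Gamma_Z\theta\ge n-3$. Let $G$ be a lift of $\theta$, with a map from $G|_{\check W}$ to an exact lift $F_W$ of $\theta|_W$. Let $d$ be $n-7$ or $n-6$. Then this map extends to a map $G\to F$, where $F$ is an exact lift of $\theta$ which restricts to $F_W$, $\Gamma_ZF\ge d$, and $F/G$ is tame over $\mu^{-1}Z$.

Moreover, suppose that $F'$ restricts to $F_W$, with $\Gamma_ZF'\ge d+1$ and $\Gamma_Z\mu_*F'\ge n-3$. Then every map $G\to F'$ which extends the given one factors through $F$.
\end{sub}

\begin{proof}
Push $G$ out along the extension by zero of $G|_{\check W}\to F_W$. We get a lift $G_1$ which restricts to $F_W$ and has the stalks of $G$ over $Z$. The sheaf $E=\mu_*G_1/\theta$ is supported on $Z$ and is $\le n-4$. So $\mu_*G_1=\theta\oplus E$. Put $G_2=G_1/\mu^*E$.

Lemma \ref{one}(b) gives $N''\to\Gamma_ZG_2$ with $N''\le d$, $\mu_*N''=0$ and cofiber $\ge d$. Take $F=G_2/N''$. It is tame since $\Sigma N''\le n-5$, and it is a lift by \eqref{nu}. For the last statement, all maps $E\to\mu_*F'$ and $N''\to F'$ are null.
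\end{proof}

We return to the proof of Lemma \ref{move}. Put $F_U=v_1^\sharp\Om|_{\check U}$, which is exact by \eqref{mu}. The lift $v_2^\sharp\Om$ equals $\Om$ over $B$ and $\mu^*\theta_2$ over $O\times J$, since $w$ is maximal. So over $\check U$ it maps to $F_U$, with tame cofiber. We apply Lemma \ref{hull} in three rounds.

First apply it on $S_0$, with $W=U$ and $d=n-6$, to the coproduct of the two lifts $\check\iota_k^*v_k^\sharp\Om$. Call the result $F_0$.

Next apply it on $S_k$, $k=1,2$, with $W=U$ and $d=n-7$, to the coproduct of $v_k^\sharp\Om$ and $r_k^\sharp F_0$. Call the result $F_k$. This coproduct maps to $\check\iota_{k*}F_0$. So the last part of Lemma \ref{hull} gives a map $\check\iota_k^*F_k\to F_0$.

Finally glue $F_1$ and $F_2$ to an exact lift over $W=S_3\sm e_3$. Over $W$, the lift $u_1^\sharp F_1$ maps to it: by the identity over $S_1$, and by
$$r_2^\sharp\check\iota_1^*F_1\to r_2^\sharp F_0\to F_2$$
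over $S_2$. The same holds for $u_2^\sharp F_2$. Apply Lemma \ref{hull} with $d=n-7$ to the coproduct of these two, and call the result $F_3$.

For $k=1,2$ the map $\check u_k^*F_k\to F_3$ satisfies (H2), with $Z_0=\{e_3\}$. Indeed $\Gamma_{S_3\sm U}F_3\ge n-7$, and $\theta_3$ has the same stalk at $e_3$ and at $e_k$.

The sheaf $F_k/v_k^\sharp\Om$ is tame and $\le n-3$. Together with (i), this shows that $\check v_k^*\Om\to F_k$ satisfies (R1). It also shows that $\check v_{k*}F_k/\Om\le n-3$, and $v_{k*}\theta_k=\om$. Restriction to the open set $\check B$ gives a retraction $\check v_{k*}F_k\to\Om$, so (R3) holds. Thus each $\theta_k$, $k=1,2,3$, inherits a trace from $\om$.

Only the connectivity of the traces is missing, and we supply it by attaching an arc. For $k=1,2,3$, let $\Pi_k$ be the direct image in $S_k$ of the sheaf $D$ of the path
$$b>e_k<(b,1)>(b,2).$$
Thus $\Pi_k=I_{e_k}\sqcup_{I_{(b,1)}}I_{(b,2)}$. Let $\om_k=\theta_k\sqcup_{I_b}\Pi_k$, where $I_b\to\theta_k$ is the unique class of trace $1$. For $t\in B$ we have $\om_k(t)=\theta_k(t)$, and for $t\notin B$ we have $\om_k(t)=\theta_k(t)\oplus\Sph$. By (ii), $D_{S_k}/\om_k\ge n-11$.

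For $k=1,2$ we have $v_{k*}\Pi_k=I_b$. So $\Om_k=F_k\cup\om_k$ is a model and $v_k$ is a refinement. Push $F_3$ out along $\check u_k^*F_k\to\check u_k^*\Om_k$ and apply Lemma \ref{split}. We obtain $\Om_k^\circ$ satisfying (H2) over $\Om_k$, with $\Om_k^\circ/F_3\le1$. Since $\Gamma_{S_3\sm S_k}\theta_3\ge n-3$, the extension $\theta_3\to\om_k^\circ$ is determined by its restriction to $S_k$. Hence $\om_3=\om_k^\circ\sqcup_{I_{e_k}}I_{e_3}$. This is the pushout of (H3) for $A=\Sph$. So
$$\Om_3=(\Om_1^\circ\sqcup_{F_3}\Om_2^\circ)\cup\om_3$$
makes both $u_1$ and $u_2$ handles.
\end{proof}

We now construct the space. Let $B_1$ be the face poset of $M$ and let $\Om_1=\mu^*D_{B_1}$. The stalks of $D_{B_1}$ are $\Sigma^n\Sph$ at interior simplices and $0$ at boundary simplices, and the maps between the former are equivalences. So this is a model. It is realized by $Y_1=M$.

There are countably many models up to equivalence. By amalgamation and the usual bookkeeping, we can choose morphisms $B_1\leftarrow B_2\leftarrow\cdots$ with the following properties. All their compositions are denoted by $p$.
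\begin{itemize}
\item[(G1)] For all morphisms $a:B_i\to E$ and $f:E'\to E$, there are $l\ge i$ and a morphism $a':B_l\to E'$ with $fa'=ap$.
\item[(G2)] Each $B_l$ has a realization $Y_l$, and $B_{l+1}\to B_l$ is a morphism to $(B_l)_{Y_l}$ followed by the refinement of Lemma \ref{fine}.
\end{itemize}
By (G2), each $t\in B_{l+1}$ determines a closed simplex $q(t)\subset Y_l(pt)$, and $q$ preserves order. Choose a map $\phi_l:Y_{l+1}\to Y_l$ with $\phi_lY_{l+1}(t)\subset q(t)$. We define
$$X=\varprojlim\,(Y_l,\phi_l),$$
with projections $\alpha_l:X\to Y_l$.

Give $\prod Y_i$ the metric $\sum2^{-i}d_i$, where $d_i\le1$ is a metric on $Y_i$. Embed $Y_l$ in the product by using the maps $\phi$ for earlier coordinates and base points for later ones. Before choosing $B_{l+1}$, we subdivide $Y_l$ so that its mesh is at most $2^{-l}$. Then the sets $Y_l(t)$ have diameter $O(2^{-l})$, and $\phi_l,\alpha_l$ move points by $O(2^{-l})$, with absolute constants.

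\begin{lemma}\label{anr}
$X$ is a compact ANR of dimension $n$, homotopy equivalent to $M$.
\end{lemma}

\begin{proof}
For $t\in B_l$ consider $\phi_l:Y_{l+1}(p^{-1}\bar t\,)\to Y_l(t)$. Stably it is the map
$$(p_*\om_{l+1})(t)\to\Sigma^\infty|p^{-1}\bar t\,|_+\to\Sigma^\infty Y_l(t)_+.$$
This is an equivalence by Lemma \ref{fine}, because morphisms preserve traces. The source of $\phi_l$ here is a homotopy colimit of simply connected spaces over the simply connected poset $p^{-1}\bar t$. So both spaces are simply connected, and the map is a homotopy equivalence.

By induction over $B_l$, the map $\phi_l$ has a homotopy inverse $\psi_l$ which respects these subcomplexes, as do the two homotopies. So $\psi_l$ and the homotopy $\psi_l\phi_l\simeq\mathrm{id}$ move points by $O(2^{-l})$. The maps $\psi_k\cdots\psi_l$ therefore converge to $\beta_l:Y_l\to X$, which moves points by $O(2^{-l})$. We have homotopies
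$$\beta_l\alpha_l=\beta_{l+1}\psi_l\phi_l\alpha_{l+1}\simeq\beta_{l+1}\alpha_{l+1}$$
of size $O(2^{-l})$. Their infinite concatenation is a homotopy from $\beta_l\alpha_l$ to the identity, again of size $O(2^{-l})$. By Hanner's theorem $X$ is an ANR.

We have shown that $\beta_1\alpha_1\simeq\mathrm{id}$. For large $l$, the map $\alpha_1\beta_l$ is close to the homotopy equivalence $\phi_1\cdots\phi_{l-1}$, hence homotopic to it. So $\alpha_1$ is a homotopy equivalence.

Finally $\dim X\le n$, since $\dim Y_l\le n$. Let $\sigma\in B_1$ be an $n$-simplex. The pairs $\big(Y_l(p^{-1}\bar\sigma),Y_l(p^{-1}(\bar\sigma\sm\sigma))\big)$ form an inverse sequence of homotopy equivalences. Its limit is a compact pair in $X$ with $n$-th \v Cech cohomology $\mathbb Z$. So $\dim X=n$.
\end{proof}

Let $\XX=\varprojlim B_l$, a profinite set with projections $p_l$. A \emph{chart} is a map $a:\XX\to E$ which is some $p_l$ followed by a morphism. Charts are surjective. By (G1), a chart to $E$ lifts to a chart through any morphism to $E$. We measure distances in a poset by its comparability graph. Maps of posets do not increase them.

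\begin{lemma}\label{push}
Let $a:\XX\to B$ be a chart and let $\xi\in\XX$. Let $W\subset B$ be a connected open set containing $a\xi$, and let $w\in W$ be maximal. Then there is a chart $a':\XX\to B$ with $a'\xi=w$ such that, for each $\zeta\in\XX$, either $a'\zeta=a\zeta$ or both lie within distance $2$ of $W$.
\end{lemma}

\begin{proof}
Say that a chart $a$ is \emph{deep} in $E\subset B$ if $a=f\tilde a$, where $f$ is a refinement, $\tilde a$ is a chart, and $f$ maps the closure of $\tilde a\xi$ into $E$.

Every chart $a$ is deep in some $O_{b_0}$, and then $b_0\le a\xi$. Indeed, lift $a$ through $B_Y\to B$, where the realization $Y$ is a barycentric subdivision. The labels of the vertices of a simplex of $Y$ then have a least element. So the closure of any point of $B_Y$ maps into some $O_{b_0}$.

We claim the following. If $a$ is deep in $O=O_b$ and $w\in O$ is any maximal element, then there is a chart $a'$, deep in $\{w\}$, such that for each $\zeta$ either $a'\zeta=a\zeta$ or both lie in $O$.

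Write $a=f_0\tilde a$, with $f_0:B_0\to B$ as in the definition, and let $C$ be the closure of $\tilde a\xi$. Take the models of Lemma \ref{move}. In $B_0\times_BS_1\times_BS_1\times_BS_1$, remove the closed set
$$\{t_0\in C,\ \ t_1,t_2,t_3\notin O\times3\}.$$
What remains is a product domain $T$. Indeed, over $C$ the fibers of $v_1$ are paths with one point in $O\times3$. So the fibers of the projections in the definition are points, paths, products of two paths, or wedges of two paths.

By Lemma \ref{RR}, the chart $\tilde a$ lifts to a model over $T$. This gives three charts $a_c:\XX\to S_1$ with $v_1a_c=a$. Since $\tilde a\xi\in C$, one of them has $a_c\xi\in O\times3$. Lift this one to a chart $\hat a$ through $u_1$, and put $a'=v_2u_2\hat a$. Then $u_2\hat a\xi\in O\times3$. Its closure lies in $O\times\{2,3\}$, which $v_2$ maps to $w$. The maps $v_1u_1$ and $v_2u_2$ agree on $B\subset S_3$, and both send the other points into $O$. This proves the claim.

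Now choose a maximal $w_0\ge a\xi$. Choose $b_1,w_1,\dots,b_k,w_k=w$ in $W$, with $w_i$ maximal and $w_{i-1}\ge b_i\le w_i$. Apply the claim to $(b_0,w_0),\dots,(b_k,w_k)$ in turn. Every $O_{b_i}$ lies within distance 2 of $W$, so the lemma follows.
\end{proof}

It remains to show that $X$ is homogeneous. For $\xi\in\XX$ let $\chi(\xi)$ be the point of $\varprojlim Y_l(p_l\xi)$. This set is nonempty, and it is a single point by the diameter estimate. The map $\chi:\XX\to X$ is continuous. It is onto, because for $x\in X$ the sets $\{t:\alpha_lx\in Y_l(t)\}$ form an inverse sequence of nonempty finite sets. We need three observations.
\begin{itemize}
\item[(a)] If $\chi\xi=\chi\eta$, then $\dist(a\xi,a\eta)\le2$ for every chart $a$. Indeed, if $Y_l(t)$ meets $Y_l(t')$, then $t$ and $t'$ have a common lower bound.
\item[(b)] If $\dist(p_l\xi,p_l\eta)$ is bounded along infinitely many $l$, then $\chi\xi=\chi\eta$. This follows from the diameter estimate.
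\item[(c)] For each $i$ and all large $l$, elements of $B_l$ at distance at most $10$ have images in $B_i$ at distance at most $2$. This holds because disjoint sets $Y_i(t)$, $Y_i(t')$ are a positive distance apart.
\end{itemize}

Let $\xi,\eta\in\XX$. We construct models $E_i$, morphisms $r_i:E_{i+1}\to E_i$ and charts $a_i,a_i':\XX\to E_i$, such that $a_i\xi$ and $a_i'\eta$ are comparable. To begin, put $E_1=B_1$ and $a_1'=p_1$. Since $B_1$ is connected, Lemma \ref{push} gives $a_1$ with $a_1\xi\ge a_1'\eta$.

Suppose that $i$ is odd. Write $a_i'=r_ip_l$ with $l\ge i$. By (c) we may take $l$ so large that $r_i$ sends elements at distance at most 10 to elements at distance at most 2. Put $E_{i+1}=B_l$ and $a'_{i+1}=p_l$. Lift $a_i$ to a chart $\tilde a$ through $r_i$. Let $z$ be the smaller of $a_i\xi$ and $a_i'\eta$. The open set $W=r_i^{-1}O_z$ is connected, and it contains $\tilde a\xi$ and $a'_{i+1}\eta$. Lemma \ref{push} changes $\tilde a$ into a chart $a_{i+1}$ with $a_{i+1}\xi\ge a'_{i+1}\eta$. At every point of $\XX$ we have $\dist(r_ia_{i+1},a_i)\le6$. For even $i$ we do the same with the two sides exchanged.

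By downward induction on $i$, for all $k>i$ we have
$$\dist(r_i\cdots r_{k-1}a_k,\ a_i)\le8,\qquad\dist(r_i\cdots r_{k-1}a'_k,\ a'_i)\le8.$$
Consider the closed relation
$$\mathcal R=\{(\zeta,\zeta')\in\XX\times\XX:\ \dist(a_i\zeta,a_i'\zeta')\le16\text{ for all }i\}.$$
It contains $(\xi,\eta)$. Given $\zeta$, choose $\zeta'_k$ with $a'_k\zeta'_k=a_k\zeta$. Any limit point $\zeta'$ of the $\zeta_k'$ has $(\zeta,\zeta')\in\mathcal R$. By symmetry, $\mathcal R$ projects onto both factors.

Suppose that $(\zeta_1,\zeta_1')$ and $(\zeta_2,\zeta_2')$ lie in $\mathcal R$ and that $\chi\zeta_1=\chi\zeta_2$. By (a), $\dist(a_i'\zeta_1',a_i'\zeta_2')\le34$ for all $i$. Infinitely many $a_i'$ are projections $p_l$, with $l$ unbounded. So $\chi\zeta_1'=\chi\zeta_2'$ by (b). The converse holds by symmetry.

The image of $\mathcal R$ in $X\times X$ is therefore the closed graph of a bijection. As $X$ is compact, this bijection is a homeomorphism, and it takes $\chi\xi$ to $\chi\eta$. So $X$ is homogeneous. With Lemma \ref{anr} this proves Theorem \ref{main}; for the last assertion take $M$ to be a disc. \qed

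\end{document}
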